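\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
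\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\HY}{HY}
\DeclareMathOperator{\HHH}{HHH}

\begin{document}

\title[The $n!$ theorem over the integers]{The $n!$ theorem, torus links and the McKay correspondence in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isospectral Hilbert scheme of the plane over $\Z$ is flat over the Hilbert scheme. Thus Haiman's $n!$ theorem holds in every characteristic. The proof is elementary and does not use polygraphs. Its main step describes the functions on the union of the graphs of all permutations by congruences. We deduce that the integral $y$-ified homology of the $(n,nk)$ torus link, in Hochschild degree zero, is the $k$-th power of the ideal generated by alternating polynomials. We also prove a derived McKay correspondence for the Hilbert scheme in every characteristic, with a Schur algebra in place of the skew group algebra.
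\end{abstract}

\maketitle

\section{Introduction}

The Khovanov--Rozansky homology of torus links is closely tied to the Hilbert scheme of points in the plane \cite{AH17,GNR21,GH22}. Link homology is defined over the integers \cite{Kra10}. The geometry on the other side rests on Haiman's $n!$ theorem \cite{Hai01}, which was proved in characteristic zero, and results such as those of \cite{GH22,BGHW25} inherit this restriction. In this paper we prove the $n!$ theorem over $\Z$.

Our starting point is the work of Abel and Hogancamp \cite{AH17}. They match a stable homology of torus links with one chart of the Hilbert scheme by studying $\Q[\xx]\otimes_{\Q[\xx]^{S_n}}\Q[\xx]$. This is the ring of functions on the union of the graphs of all permutations of $n$ points on a line. Their key tools are a Frobenius extension and some explicit products which vanish on most of these graphs. We find the corresponding structure for $n$ points in the plane, where it controls every chart.

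Fix $n\geq 1$ and put $W=S_n$. Let $S=\Z[x_1,y_1,\ldots,x_n,y_n]$, with $W$ permuting the points $z_i=(x_i,y_i)$. Put $R=\Z[y_1,\ldots,y_n]$ and $I_{ij}=(x_i-x_j,y_i-y_j)\subset S$. Everything below grows out of an interpolation theorem.

\begin{theorem}\label{thm-interp}
Let $(f_w)_{w\in W}$ be a family of elements of $S$. There is a polynomial $F\in S\otimes_\Z S$ with
\[
F(z_1,\ldots,z_n;z_{w(1)},\ldots,z_{w(n)})=f_w\qquad\text{for all }w
\]
if and only if $f_w-f_{(ij)w}\in I_{ij}$ for all $w$ and all $i\neq j$.
\end{theorem}

Let $\Alt=\sum_w\sgn(w)w$, let $\cA=\Alt(S)$ be the group of alternating polynomials, and put $J=\cA S$.

\begin{theorem}\label{thm-J}
For all $k\geq 0$ we have $J^k=\bigcap_{i<j}I_{ij}^k$, and $J^k$ is a free $R$-module. The same holds with $\Z$ replaced by any field.
\end{theorem}

Let $H$ be the Hilbert scheme of $n$ points in $\mathbb A^2_\Z$. The \emph{isospectral Hilbert scheme} $X\subset H\times(\mathbb A^2)^n$ is the closure of the locus of $n$ distinct points together with an ordering. Our main theorem is the following.

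\begin{theorem}\label{thm-main}
The projection $X\to H$ is finite and flat of degree $n!$, and $X$ is normal and Gorenstein. For every field $\kk$, the base change $X_\kk$ is normal and Gorenstein, and it is the reduced fibre product of $H_\kk$ and $(\mathbb A^2_\kk)^n$ over the symmetric power.
\end{theorem}

The pushforward $P$ of $\cO_X$ is therefore a vector bundle on $H$, an integral form of the Procesi bundle. For a set $D$ of $n$ monomials in $x,y$, put $\Delta_D=\det(m(z_i))_{m\in D,\,1\le i\le n}$. We identify a partition $\lambda$ of $n$ with the set of monomials $x^ay^b$, $(a,b)\in\lambda$. The \emph{contraction} of a monomial $m'$ by a monomial $m$ is $m'/m$ if $m$ divides $m'$, and is zero otherwise.

\begin{corollary}\label{cor-GH}
Over every field, the contractions of $\Delta_\lambda$ by all monomials span a space of dimension $n!$.
\end{corollary}

In characteristic zero, dividing each monomial by the factorials of its exponents turns contractions into derivatives and rescales $\Delta_\lambda$. So this is the $n!$ conjecture of Garsia and Haiman \cite{GH93}, in the form which makes sense in all characteristics.

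Let $\FT$ be the Rouquier complex of the positive full twist on $n$ strands, with integer coefficients. We write $\HHH^0$ and $\HY^0$ for the Hochschild degree zero parts of triply graded homology and of its $y$-ification. Let $U_\lambda\subset H$ be the chart on which the monomials in $\lambda$ are a basis of the tautological bundle.

\begin{theorem}\label{thm-links}
There is an isomorphism of $S$-algebras $\bigoplus_{k\geq0}\HY^0(\FT^k)\cong\bigoplus_{k\geq0}J^k$, and $\HHH^0(\FT^k)\cong J^k/(\yy)J^k$. The colimit of the groups $\HHH^0(\FT^k)$ under multiplication by $\Delta_\lambda$ is $\cO(X|_{U_\lambda})/(\yy)$.
\end{theorem}

In characteristic zero, the Procesi bundle gives an equivalence between the derived categories of $H_\kk$ and of $S_\kk\rtimes W$ \cite{BKR01,Hai02}. This fails in characteristic $p\leq n$, where $S_\kk\rtimes W$ has infinite global dimension. The correct replacement is the Schur algebra of $\kk[x,y]$,
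\[
\Lambda=\big(\operatorname{Mat}_n(\kk[x,y])^{\otimes n}\big)^{W}.
\]

\begin{theorem}\label{thm-McKay}
The sheaf $\bP=(P\otimes(\Z^n)^{\otimes n})^W$ is a vector bundle on $H$. For every algebraically closed field $\kk$, the functor
\[
R\Gamma(\bP_\kk\otimes-)\colon D^b(\operatorname{coh}H_\kk)\longrightarrow D^b(\Lambda\text{-}\mathrm{mod})
\]
is an equivalence. The algebra $\Lambda$ is a noncommutative crepant resolution of the $n$-th symmetric power of $\mathbb A^2_\kk$.
\end{theorem}

\subsection{A comparison with earlier work}
In characteristic zero, Theorems \ref{thm-J} and \ref{thm-main} and Corollary \ref{cor-GH} are due to Haiman \cite{Hai01}. His argument passes through the polygraph theorem and then averages over products of symmetric groups. Still in characteristic zero, a form of Theorem \ref{thm-interp} was deduced from Haiman's work by Boixeda Alvarez and Losev \cite{BAL24}, and Theorem \ref{thm-links} is due to Gorsky and Hogancamp \cite{GH22}, who treat all Hochschild degrees. Procesi bundles in large characteristic are constructed by quantization in \cite{BK04,BFG06}. We know of no earlier treatment of the primes $p\leq n$.

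Our proofs of Theorems \ref{thm-interp}--\ref{thm-main} use none of these results, so they also give a new proof of the $n!$ theorem over $\mathbb C$. We borrow three ideas.
\begin{enumerate}
\item Comparing a free $R$-module with a larger module in codimension one is Haiman's method.
\item Modules defined by congruences like ours describe the homology of affine Springer fibres \cite{GKM04,Kiv20,CO18}. Our construction of their bases, by crossing walls along a straight line, is an algebraic version of the cell bases of Coulomb branches \cite{BFN18,Web16}.
\item The last step of the proof of Theorem \ref{thm-McKay} follows \cite{BKR01,VdB04}.
\end{enumerate}

\subsection{The idea of the proof}
The difficulty is to show that a module defined by congruences is \emph{generated by polynomials}. We start with its symmetric elements and break the symmetry one point at a time. At each step we adjoin an auxiliary point $\zeta$ and then set $\zeta=z_m$. The kernel of this evaluation consists of the elements which vanish whenever $\zeta$ is one of $z_1,\ldots,z_m$. After translating $\zeta$ to the origin, this kernel is again a module to which the wall-crossing construction applies, so it is free. The Auslander--Buchsbaum formula then reduces surjectivity of the evaluation to the case of two points.

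\subsection{Outline of the paper}
In \S\ref{sec-graphs} we state a theorem on leading terms and deduce Theorem \ref{thm-interp}. In \S\ref{sec-iso} we prove Theorems \ref{thm-J} and \ref{thm-main}. Torus links are treated in \S\ref{sec-links} and the McKay correspondence in \S\ref{sec-mckay}. The theorem on leading terms is proved in \S\ref{sec-comb}, which depends only on \S\ref{subsec-modules} and the definitions in \S\ref{subsec-leading}.

\section{Functions on the union of graphs}\label{sec-graphs}

In this section we introduce the modules $\cG_k$ and find generators for them.

\subsection{The modules $\cG_k$}\label{subsec-modules}
Put $\delta_{ij}=y_i-y_j$. We let $S$ act on $\Fun(W,S)$ componentwise, and we let $W$ act by $(\sigma f)_w=\sigma(f_{\sigma^{-1}w})$.

\begin{definition}
For $k\geq-1$ and $i\neq j$, put
\[
\cP_{ij}(k)=\{f\in\Fun(W,S)\;:\;f_w\in I_{ij}^k\text{ and }f_w-f_{(ij)w}\in I_{ij}^{k+1}\text{ for all }w\},
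\]
where $I_{ij}^{-1}=I_{ij}^0=S$. For $k\geq0$ put $\cG_k=\bigcap_{i<j}\cP_{ij}(k)$ and $J^{(k)}=\bigcap_{i<j}I_{ij}^k$.
\end{definition}

\begin{lemma}\label{lem-P}
Write $\tau=(ij)$, $I=I_{ij}$ and $\cP=\cP_{ij}$.
\begin{enumerate}
\item $I\cP(k)\subset\cP(k+1)\subset\cP(k)$, and the first inclusion is an equality if $k\geq0$.
\item $\tau$ preserves $\cP(k)$ and acts on $\cP(k)/\cP(k+1)$ by $(-1)^k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inclusions are clear. For $k\geq 0$, on each coset $\{w,\tau w\}$ the module $\cP(k)$ is spanned by the pairs $(g,g)$ with $g\in I^k$ and $(h,0)$ with $h\in I^{k+1}$. This gives the equality.

For (2), note that $\tau$ acts on $I^k/I^{k+1}$ by $(-1)^k$. Let $f\in\cP(k)$, and put $g=f-(-1)^k\tau f$ and $h=f_w-f_{\tau w}\in I^{k+1}$. Then $g_w\equiv h\equiv0$ modulo $I^{k+1}$, and $g_w-g_{\tau w}=h+(-1)^k\tau(h)\in I^{k+2}$.
\end{proof}

\subsection{Leading terms}\label{subsec-leading}
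Fix $\epsilon\in(-\frac18,\frac18)^n$ with algebraically independent coordinates. Let
\[
V=\{c+w(\epsilon)\;:\;c\in\Z^n,\ w\in W\}\subset\mathbb R^n.
\]
For $v=c+w(\epsilon)$ put $c(v)=c$, and let $[v]$ be the function on $W$ with value $\xx^c$ at $w$ and zero elsewhere. Then $\sigma[v]=[\sigma v]$ and $\xx^{c'}[v]=[v+c']$. Each $f\in\Fun(W,R[\xx^{\pm1}])$ is uniquely a finite sum $\sum f(v)[v]$ with $f(v)\in R$, and its \emph{support} is the set of $v$ with $f(v)\neq 0$. The elements of $\Fun(W,S)$ are those supported on $V^+=\{v:c(v)\in\Z_{\geq0}^n\}$.

\begin{definition}
Let $\mu$ be a composition of $n$ with Young subgroup $W_\mu$. Let $k\geq0$, $\ell\in\{k,k+1\}$ and $m\in\{0,\mu_1\}$. Then $M(k,\ell,\mu,m)$ is the set of $f\in\cG_k$ such that
\[
\sigma f=\sgn(\sigma)^\ell f\quad(\sigma\in W_\mu),\qquad f_w\in(x_i,y_i)\quad(w\in W,\ i\leq m).
\]
\end{definition}

A \emph{base point} for $\mu$ is a rational point $b\in(-\frac18,\frac18)^n$ with $b_1\geq\cdots\geq b_n$ and with stabilizer $W_\mu$. We have
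\[
|v-b|^2=|c-b|^2+2\,w^{-1}(c-b)\cdot\epsilon+|\epsilon|^2 .
\]
It follows that two points of $V$ are equidistant from $b$ only if they lie in one $W_\mu$-orbit.

Call a pair $i<j$ \emph{inner} if $b_i=b_j$. Put $k_{ij}=\ell$ for inner pairs and $k_{ij}=k$ for the others. Let $\nu_{ij}(v)$ be the number of hyperplanes $a_i-a_j=r$, $r\in\Z$, which meet the closed segment from $v$ to $b$. For $v\in V^+$ define
\[
e_v=\prod_{i<j}\delta_{ij}^{\max(0,\,k_{ij}+1-\nu_{ij}(v))}\prod_{i\leq m,\ c_i(v)=0}y_i .
\]

\begin{theorem}\label{thm-leading}
Let $M=M(k,\ell,\mu,m)$ and $v\in V^+$.
\begin{enumerate}
\item If $f\in M$ is supported in the closed ball of radius $|v-b|$ about $b$, then $e_v$ divides $f(v)$.
\item For each $g\in R$ there is $f\in M$, homogeneous in $\xx$, with $f(v)=ge_v$, whose support outside $W_\mu v$ lies in the interior of that ball.
\end{enumerate}
\end{theorem}

We prove this in \S\ref{sec-comb}. Now filter $M$ by the radius of the support. By the theorem, the subquotients are isomorphic to $R$, one for each $W_\mu$-orbit in $V^+$. Since $R$ is free over $R^{W_\mu}$, we obtain the following.

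\begin{corollary}\label{cor-free}
In each $\xx$-degree, $M(k,\ell,\mu,m)$ is a free $R^{W_\mu}$-module of finite rank.\qed
\end{corollary}

\begin{example}
Let $n=2$, $k=m=0$ and $\mu=(1,1)$. In $\xx$-degree $d$ there are $2d+2$ points of $V^+$. Exactly one has $\nu_{12}(v)=0$. For this point $e_v=\delta_{12}$, and for the others $e_v=1$. This matches the single congruence $f_e\equiv f_{(12)}$ modulo $I_{12}$.
\end{example}

\subsection{Breaking the symmetry}
Fix $k\geq 0$. Let $S_m\subset W$ permute the first $m$ points, and let $M_m\subset\cG_k$ be the submodule on which $S_m$ acts by $\sgn^k$. Let $\zeta=(\xi,\eta)$ be a new pair of variables, fixed by $W$.

\begin{proposition}\label{prop-step}
For $2\leq m\leq n$, the map $\ev\colon M_m[\zeta]\to M_{m-1}$ which sets $\zeta=z_m$ is surjective.
\end{proposition}
\begin{proof}
Put $T=R^{S_m}[\eta]$ and $T'=R^{S_{m-1}}$. These are polynomial rings over $\Z$, and $\eta\mapsto y_m$ identifies $T'$ with $T/(\prod_{i\leq m}(\eta-y_i))$. We grade by total degree in $\xx$ and $\xi$, so that all graded pieces below are finitely generated.

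\emph{Step 1: the image is projective over $T'$.} By symmetry, $\ker(\ev)$ consists of the elements which vanish at $\zeta=z_i$ for every $i\leq m$. The substitution $z_i\mapsto z_i+\zeta$, made for all $i$, commutes with $W$ and preserves $\cG_k[\zeta]$ and $T$. It carries $\ker(\ev)$ onto $N[\zeta]$, where
\[
N=M(k,k,(m,1,\ldots,1),m).
\]
By Corollary \ref{cor-free}, both $\ker(\ev)$ and $M_m[\zeta]$ are free over $T$. So the image has projective dimension at most one over $T$. By the Auslander--Buchsbaum formula it is maximal Cohen--Macaulay over the regular ring $T'$, hence projective.

\emph{Step 2: the cokernel vanishes in codimension one.} Let $f\in M_{m-1}$. The element
\[
\sum_{\sigma\in S_m/S_{m-1}}\sgn(\sigma)^k\,\sigma\Big(f\prod_{l<m}(\eta-y_l)\Big)\in M_m[\zeta]
\]
evaluates to $f\prod_{l<m}\delta_{ml}$. So the cokernel vanishes at all height one primes of $T'$ except possibly $\mathfrak p=\delta_{1m}R\cap T'$.

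Let $\tau=(1\,m)$ and $f_\pm=f\pm(-1)^k\tau f$. By Lemma \ref{lem-P}, $f_-$ lies in $I_{1m}\cP_{1m}(k)$. Applying $1-(-1)^k\tau$ to such an expression gives
\[
2f_-=(x_m-x_1)g_1+(y_m-y_1)g_2,\qquad g_i\in\cP_{1m}(k),\quad\tau g_i=(-1)^kg_i .
\]
Put $G=2f_++(2\xi-x_1-x_m)g_1+(2\eta-y_1-y_m)g_2$. Then $\tau G=(-1)^kG$ and $\ev(G)=4f$.

Let $u$ be the product of $\delta_{ij}^{2k+2}$ over all pairs $i<j$ other than $(1,m)$. Then $uG\in\cG_k[\zeta]$, and so
\[
G'=\sum_{\sigma\in S_m}\sgn(\sigma)^k\,\sigma\Big(uG\prod_{1<l<m}(\eta-y_l)\Big)\in M_m[\zeta].
\]
Only the terms with $\sigma\in S_{m-1}\cup S_{m-1}\tau$ survive evaluation, and the two cosets contribute equally. Hence $\ev(G')=8u'f$, where
\[
u'=\sum_{\sigma\in S_{m-1}}\sigma\Big(u\prod_{1<l<m}\delta_{ml}\Big)\in T'.
\]
The terms with $\sigma(1)\neq1$ are divisible by $\delta_{1m}$. The other $(m-2)!$ terms are equal to each other and are not divisible by $\delta_{1m}$. So $8u'\notin\mathfrak p$, and the cokernel vanishes at $\mathfrak p$.

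A projective $T'$-module is the intersection of its localizations at height one primes. Since $M_{m-1}$ is torsion free, the two steps show that it equals the image.
\end{proof}

For $g\in J^{(k)}$, put $\hat g=(\sgn(w)^kw(g))_{w\in W}$. Since $(ij)$ acts on $I_{ij}^k/I_{ij}^{k+1}$ by $(-1)^k$, we have $\hat g\in\cG_k$. Thus $g\mapsto\hat g$ is an $R^W$-linear isomorphism $J^{(k)}\to M_n$. Proposition \ref{prop-step} says that $M_{m-1}=\Z[x_m,y_m]M_m$, and $M_1=\cG_k$. We conclude:

\begin{theorem}\label{thm-gen}
The $S$-module $\cG_k$ is generated by the elements $\hat g$ with $g\in J^{(k)}$.\qed
\end{theorem}

For $k=0$ this is the ``if'' part of Theorem \ref{thm-interp}. The ``only if'' part is clear.

\section{The isospectral Hilbert scheme}\label{sec-iso}

In this section we deduce the $n!$ theorem from Theorem \ref{thm-gen}.

\subsection{Powers of $J$}
\begin{proof}[Proof of Theorem \ref{thm-J}]
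Clearly $J^k\subset J^{(k)}$. Suppose that $J^{(k)}=J^k=\cA^kS$, and let $f\in J^{(k+1)}$. The function with value $f$ at the identity and zero elsewhere lies in $\cG_k$, so it equals $\sum_if_i\hat g_i$ with $f_i\in S$ and $g_i\in J^{(k)}$. We may take $g_i=a_ih_i$ with $a_i\in\cA^k$ and $h_i\in S$. Then $(\hat g_i)_w=a_iw(h_i)$. Taking the alternating sum of the components gives
\[
f=\sum_if_i\,a_i\Alt(h_i)\in J^{k+1}.
\]
By induction, $J^k=J^{(k)}$ for all $k$.

By Corollary \ref{cor-free}, $J^{(k)}\cong M_n$ is free over $R^W$. So each of its $\xx$-graded pieces is a maximal Cohen--Macaulay graded $R$-module, hence free.

Let $\kk$ be a field. Since $S/J^{(k)}$ has no $\Z$-torsion, $J^k\otimes\kk$ is the ideal $J_\kk^k\subset S_\kk$, which is therefore free over $\kk[\yy]$. After inverting all the $\delta$'s except $\delta_{ij}$, the ideal $J^k$ becomes $I_{ij}^k$. So $J_\kk^k$ agrees with $\bigcap I_{ij}^kS_\kk$ at every height one prime of $\kk[\yy]$. By freeness the two ideals are equal.
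\end{proof}

\subsection{A Frobenius extension on every chart}
By Fogarty's theorem \cite{Fog68}, $H$ is smooth over $\Z$ with geometrically irreducible fibres of dimension $2n$. In particular it is integral. It is covered by the affine charts $U_\lambda$. The ring $\cO(U_\lambda)$ is generated by the coefficients which express arbitrary monomials in the basis $\lambda$; see \cite[\S2]{Hai98}, whose argument works over any base.

On the locus of distinct points, Cramer's rule shows that these coefficients are ratios $\pm\Delta_D/\Delta_\lambda$. Conversely, each such ratio is a determinant of coefficients. The $\Delta_D$ span $\cA$, so inside $\Frac(S)$ we have
\begin{equation}\label{eq-charts}
B:=\cO(U_\lambda)=\bigcup_k\cA^k/\Delta_\lambda^k,\qquad C:=\cO(X|_{U_\lambda})=BS=\bigcup_kJ^k/\Delta_\lambda^k .
\end{equation}
Note that $S^W\subset B\subset\Frac(S)^W$. The formula
\[
\langle g,h\rangle=\Alt(gh)/\Delta_\lambda
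\]
defines a $B$-bilinear form on $C$. It takes values in $B$, because $C=BS$.

\begin{proposition}\label{prop-frob}
The $B$-module $C$ is projective of rank $n!$, and the form $\langle\ ,\ \rangle$ is perfect.
\end{proposition}
\begin{proof}
Since $\Delta_\lambda\in I_{ij}$ for all $i\neq j$, Theorem \ref{thm-interp} gives finitely many $f_i,g_i\in S$ such that $\sum_if_iw(g_i)$ is $\Delta_\lambda$ for $w=e$ and is zero otherwise. For $h\in C$ we get
\[
\sum_if_i\langle g_i,h\rangle=\Delta_\lambda^{-1}\sum_w\sgn(w)\,w(h)\sum_if_iw(g_i)=h .
\]
Thus the $f_i$ and the functionals $\langle g_i,-\rangle$ are dual bases. So $C$ is finitely generated and projective, and every functional on $C$ is given by the form. The rank is $[\Frac(S):\Frac(S)^W]=n!$, and the surjection $C\to C^\vee$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Proposition \ref{prop-frob} shows that $C$ is a Frobenius algebra of rank $n!$ over the regular ring $B$. Hence $X\to H$ is finite and flat, and $X$ and all $X_\kk$ are Gorenstein.

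By Theorem \ref{thm-J}, every power of $J$ or of $J_\kk$ is integrally closed, so the Rees algebras are normal domains. By \eqref{eq-charts}, so are $C$ and $C\otimes\kk$.

Finally, $X_\kk$ is a reduced, $W$-stable closed subscheme of the fibre product, and it surjects onto $H_\kk$. Since $W$ acts transitively on the geometric fibres of the fibre product over $H_\kk$, the two have the same points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-GH}]
Take the fibre of $C$ at the monomial ideal of $\lambda$ over $\kk$. There $\Delta_D/\Delta_\lambda$ vanishes for $D\neq\lambda$. The fibre has dimension $n!$ and is spanned by monomials. The form on it is perfect, so the matrix $\langle g,h\rangle$, indexed by pairs of monomials, has rank $n!$. The entry $\langle g,h\rangle$ is the coefficient of $\Delta_\lambda$ in $\Alt(gh)$, which is the coefficient of $gh$ in $\Delta_\lambda$. So the rows of this matrix are the contractions of $\Delta_\lambda$.
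\end{proof}

\begin{example}\label{ex-AH}
Let $\lambda=\{1,x,\ldots,x^{n-1}\}$. Here $\sum f_i\otimes g_i$ can be taken to be $\pm\prod_{i<j}(x_i\otimes1-1\otimes x_j)$. Newton interpolation gives $C=\Z[\xx,u_1,\ldots,u_n]$ with
\[
y_j=\sum_{i\leq j}u_i\prod_{l<i}(x_l-x_j).
\]
These coefficients are the polynomials $a_{ij}(\xx,\xx)$ of \cite{AH17}. So $\Q\otimes C/(\yy)$ is the stable homology ring $E$ computed there.
\end{example}

\section{Computations of torus link homology}\label{sec-links}

In this section we prove Theorem \ref{thm-links}. We use three known facts.
\begin{enumerate}
\item The $y$-ified Rouquier complexes and their crossing change maps are given by formulas with integer coefficients \cite[\S2]{BGHW25}. They give a splitting map from the $y$-ified full twist to the unit, which becomes a homotopy equivalence after inverting $\prod\delta_{ij}$. Its tensor powers induce a graded $S$-algebra map $\psi\colon\bigoplus_k\HY^0(\FT^k)\to\bigoplus_kS$.
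\item The integral triply graded homology of a positive torus link is a free abelian group, concentrated in even homological degrees \cite{HM19}.
\item Over $\Q$, the image of $\HY^0(\FT^k)$ under $\psi$ is $J^k\otimes\Q$ \cite{GH22}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm-links}]
By (2), the spectral sequence from $\HHH^0(\FT^k)\otimes R$ to $\HY^0(\FT^k)$ degenerates. So $\HY^0(\FT^k)$ is free over $R$, and its quotient by $(\yy)$ is $\HHH^0(\FT^k)$. By (1), $\psi$ is injective.

By (3) and Theorem \ref{thm-J}, the image lies in $S\cap(J^k\otimes\Q)=J^k$. The image agrees with $J^k$ after inverting $\prod\delta_{ij}$, and also after tensoring with $\Q$. So they agree at every height one prime of $R$. Since the image is free, it equals $J^k$. The statement about colimits follows from \eqref{eq-charts}.
\end{proof}

\section{A modular McKay correspondence}\label{sec-mckay}

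In this section we prove Theorem \ref{thm-McKay}. The sheaf $\bP$ is a direct sum of sheaves $P^{W_\mu}$, and every composition $\mu$ occurs. Since $|W_\mu|$ is not invertible, we must first show that these are vector bundles.

\subsection{Invariants of Young subgroups}
Put $M_k^+=M(k,k,\mu,0)$ and $M_k^-=M(k,k+1,\mu,0)$.

\begin{lemma}\label{lem-young}
The quotient $\cG_k/M^+_k$ is free over $R^W$. The map
\[
\sum_{\sigma\in W_\mu}\sgn(\sigma)^{k+1}\sigma\colon\cG_k\to M_k^-
\]
is surjective.
\end{lemma}
\begin{proof}
Fix an $\xx$-degree, so that only finitely many points of $V^+$ occur. Let $b$ be a base point for $\mu$. Choose a base point $b'$ for $(1,\ldots,1)$, so near to $b$ that the order by distance from $b'$ refines the order by distance from $b$. Let $\nu'_{ij}$ and $e'_v$ be the data of Theorem \ref{thm-leading} for $\cG_k$ and $b'$.

In each $W_\mu$-orbit, let $v^+$ be the point farthest from $b'$ and $v^-$ the nearest. For inner pairs we have $\nu'_{ij}(v^+)=\nu_{ij}(v^+)$ and $\nu'_{ij}(v^-)=\nu_{ij}(v^-)-1$. For the other pairs $\nu'_{ij}=\nu_{ij}$. Hence $e'_{v^\pm}$ is the polynomial $e_{v^\pm}$ attached to $M_k^\pm$.

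Filter by distance from $b'$. The leading terms of $M^+_k$ are exactly those leading terms of $\cG_k$ which sit at the points $v^+$. So the quotient is filtered by copies of $R$, indexed by the other points. This proves the first claim.

An element of $\cG_k$ with leading term $ge'_{v^-}[v^-]$ meets the orbit of $v^-$ only at $v^-$. So its image in $M_k^-$ has coefficient $ge_{v^-}$ there, and is otherwise supported on this orbit and on points nearer to $b$. The second claim follows by induction on the radius.
\end{proof}

\begin{proposition}\label{prop-sub}
The sheaf $P^{W_\mu}$ is locally a direct summand of $P$.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Work on a chart \eqref{eq-charts}. Let $E\subset C$ be the $W_\mu$-invariants and $E'\subset C$ the anti-invariants.

By Theorems \ref{thm-gen} and \ref{thm-J}, we have $\cG_k=\cA^k\cG_0$. Therefore $f\otimes g\mapsto(fw(g))_w$ maps $C\otimes_BC$ onto $\bigcup_k\Delta_\lambda^{-k}\cG_k$. This map is injective, because $C\otimes_BC$ is torsion free over $B$ and the map is generically an isomorphism. The group $W$ acts through the first factor, and $C$ is faithfully flat over $B$. So Corollary \ref{cor-free} and Lemma \ref{lem-young} give two facts:
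\begin{enumerate}
\item $E'$ and $C/E$ are flat over $R^W$;
\item antisymmetrization $C\to E'$ over $W_\mu$ is surjective.
\end{enumerate}
We have $\langle\sigma g,\sigma h\rangle=\sgn(\sigma)\langle g,h\rangle$. So $\langle g,-\rangle$ kills the kernel of $C\to E'$ exactly when $g\in E$, as one checks over $\Q$. Thus $E\to C$ is dual to $C\to E'$. Also $E'$ is reflexive, being the kernel of a map of projective modules, so $E^\vee=E'$. By (2), it suffices to show that $E$ is locally free.

Suppose not, and let $\mathfrak m$ be a generic point of the locus where $E$ is not free. Its residue characteristic $p$ is positive, since $E\otimes\Q$ is a summand of $C\otimes\Q$.

Near a disjoint union of two nonempty subschemes, $H$ is \'etale locally a product of two smaller Hilbert schemes. There $P$ is induced from the external product of their Procesi bundles. So $E$ is a sum of external products of sheaves to which the induction hypothesis applies. Hence $\mathfrak m$ lies over the locus $z_1=\cdots=z_n$.

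It follows that $\mathfrak m$ lies over a prime of $R^W$ of height at least $n$. By (1), the modules $E^\vee$ and $C/E$ have depth at least $n$ at $\mathfrak m$. The non-free locus of $P^{W_\mu}$ is stable under translations of the plane, so $d=\dim B_{\mathfrak m}$ satisfies $n\leq d\leq(2n+1)-2$.

Now localize at $\mathfrak m$. The depth of $E$ is at least $\min(d,n+1)$, so its projective dimension is at most $n-2$. Since $E$ is locally free on the punctured spectrum,
\[
\Ext^i(E,B_{\mathfrak m})\cong H^{i+1}_{\mathfrak m}(E^\vee)\qquad(1\leq i\leq d-2).
\]
The right side vanishes for $i\leq n-2$. So $E$ is free at $\mathfrak m$, a contradiction.
\end{proof}

\subsection{The Schur algebra}
From now on all schemes, sheaves and rings are base changed to the algebraically closed field $\kk$. Put $A=\kk[x,y]$ and $Y=\Spec S^W$. Write $\Gamma^n$ for symmetric tensors over $\kk$, so that
\[
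\Lambda=\Gamma^n(\operatorname{Mat}_n(A))=\big(S\otimes\End(\kk^n)^{\otimes n}\big)^W.
\]
This algebra is defined over $\Z$, and it acts on $\bP$.

\begin{lemma}\label{lem-nccr}
The algebra $\Lambda$ is a noncommutative crepant resolution of $Y$. For complexes with finite-dimensional total cohomology we have $\Ext^i_\Lambda(L,L')\cong\Ext^{2n-i}_\Lambda(L',L)^*$.
\end{lemma}
\begin{proof}
As an $S^W$-module, $\Lambda$ is a direct sum of rings $S^{W_\mu}$. By \cite{BM18}, the invariants of a permutation group generated by double transpositions are Cohen--Macaulay over every field. So $S^W$ and $\Lambda$ are Cohen--Macaulay.

The group $W$ acts freely outside codimension two and preserves the volume form. Hence $S^W$ is Gorenstein, and $\Lambda$ is the endomorphism ring of the reflexive module $(S\otimes(\kk^n)^{\otimes n})^W$.

It remains to see that $\Lambda$ has finite global dimension. It is graded, and $\Lambda_0=\Gamma^n(\operatorname{Mat}_n(\kk))$ is the classical Schur algebra, which has finite global dimension \cite{AB88}. So it suffices to resolve $\Lambda_0$ by finitely many projective $\Lambda$-modules.

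Let $K_\bullet$ be the simplicial free $A$-module corresponding to the Koszul resolution of $\kk$. It is homotopy equivalent to $\kk$ as a simplicial vector space. So $\Gamma^n(\operatorname{Mat}_n(\kk)\otimes K_\bullet)$ resolves $\Lambda_0$. Its terms are sums of modules $\bigotimes_i\Gamma^{\mu_i}(A^n)$, and these are summands of $\Lambda$. Its normalized complex has length at most $2n$ by \cite{DP61}.

The duality is the Calabi--Yau property of noncommutative crepant resolutions \cite[Proposition 2.4 and Theorem 3.2]{IR08}.
\end{proof}

\begin{lemma}\label{lem-hom}
For distinct closed points $I,I'\in H$ we have $\Hom_\Lambda(\bP_I,\bP_{I'})=0$.
\end{lemma}
\begin{proof}
The algebra $\Lambda$ contains the projections onto the summands $P^{W_\mu}$, the inclusions $P^{W_\mu}\to P$, and the action of $S$ on $P$. Let $\phi$ be a nonzero homomorphism. By Proposition \ref{prop-sub}, the inclusions are injective on fibres. So $\phi$ is nonzero on $P_I=S\cdot1$.

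The element $1$ spans the fibre of $P^W=\cO$, so $\phi(1)$ is a nonzero multiple of $1$. Hence $P_I$ and $P_{I'}$ are the same quotient of $S$.

This quotient determines $I$. Indeed, for $f_1,\ldots,f_n\in A$, the value of $\langle f_1(z_1),f_2(z_2)\cdots f_n(z_n)\rangle$ at $I$ is the determinant of $f_1,\ldots,f_n$ in $A/I$. Since the form is perfect, $f_1(z_1)$ vanishes in $P_I$ exactly when $f_1\in I$. So $I=I'$.
\end{proof}

\subsection{The equivalence}
By Theorem \ref{thm-J} and \eqref{eq-charts}, $X$ is flat over $\Spec R^W$, and hence so is $H$. The fibre of $H$ over $\yy=0$ therefore has dimension $n$. By translating in $x$, we see that the subschemes supported at one given point form a variety of dimension at most $n-1$. Applying this to each point of a cycle gives $\dim H\times_YH\leq2n$.

\begin{proof}[Proof of Theorem \ref{thm-McKay}]
Proposition \ref{prop-sub} and Lemma \ref{lem-nccr} give the first and last assertions. The functor $\Phi=R\Gamma(\bP\otimes-)$ has the left adjoint $\Psi=\bP^\vee\otimes^L_\Lambda-$. The composite $\Psi\Phi$ is the integral transform whose kernel is the perfect complex $\cQ=\bP^\vee\boxtimes^L_\Lambda\bP$ on $H\times H$. The counit comes from the evaluation map $\cQ\to\cO_{\mathrm{diag}}$.

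The derived fibres of $\cQ$ are dual to the complexes $R\Hom_\Lambda(\bP_I,\bP_{I'})$. So $\cQ$ has Tor-amplitude in $[-2n,0]$, and it is supported on $H\times_YH$, which has codimension at least $2n$. Off the diagonal, Lemmas \ref{lem-nccr} and \ref{lem-hom} improve the amplitude to $[-2n+1,-1]$.

By the new intersection theorem \cite[\S9.4]{BH98}, a free complex of length $s$ which is not exact has all components of its support of codimension at most $s$. So $\cQ$ is supported on the diagonal. By the acyclicity lemma, it is then a Cohen--Macaulay sheaf. The map $\cQ\to\cO_{\mathrm{diag}}$ is surjective, and it is an isomorphism over the locus of distinct points. As $\cQ$ has no embedded points, this map is an isomorphism. Thus $\Phi$ is fully faithful.

It remains to show that $\Psi$ has zero kernel. For a simple module $L$, form the triangle $L'\to L\to\Phi\Psi L$. Then $\Psi L'=0$, so $\Ext^*(L',\Phi\Psi L)=0$. By duality the triangle splits. Hence either $\Psi L=0$ or $L\cong\Phi\Psi L$, and there are no extensions between simple modules of the two kinds.

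The centre of $\Lambda$ is $S^W$, so the simple modules over a given point of $Y$ form one block. They are not all killed by $\Psi$, since $\Psi(\bP_I)=\cO_I$. So every simple module is in the image of $\Phi$. An object killed by $\Psi$ thus has no maps to shifts of simple modules, and it is zero.
\end{proof}

\section{Combinatorial results}\label{sec-comb}

In this section we prove Theorem \ref{thm-leading}.

\subsection{Divisibility of leading terms}
Fix $i<j$, and write $\delta=\delta_{ij}$, $I=I_{ij}$ and $\tau=(ij)$. We treat elements of $S$ as polynomials in $\xx$ with coefficients in $R$.

\begin{lemma}\label{lem-div}
If $\varphi\in I^k$ involves only $t\geq 1$ consecutive monomials of the progression $\xx^c(x_i/x_j)^r$, then $\delta^{\max(0,k+1-t)}$ divides $\varphi$.
\end{lemma}
\begin{proof}
Suppose that $\delta^s$ exactly divides $\varphi$, with $s<k$. Then $\varphi/\delta^s$ reduces modulo $\delta$ to a nonzero multiple of $(x_i-x_j)^{k-s}$. Hence $t\geq k-s+1$.
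\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-leading}(1)]
We first claim that $f\in\cP_{ij}(k_{ij})$. This needs proof only for an inner pair with $\ell=k+1$. In that case Lemma \ref{lem-P}(2) gives $2f\in\cP_{ij}(k+1)$, and $S/I^r$ has no $2$-torsion.

Put $\nu=\nu_{ij}(v)$. The hyperplanes $a_i-a_j\in\Z$ cut $\mathbb R^n$ into strips. Consider the orbit of $v$ under the reflections in these hyperplanes. It lies on a line perpendicular to them, and it has one point in each strip.

Number the strips consecutively, so that $v$ lies in strip $\nu$ and $b$ lies in the closure of strip $0$, but not on the wall between strips $0$ and $-1$. The point in strip $-\nu-1$ is the mirror image of $v$ in that wall, so it is farther from $b$ than $v$ is. Hence the points of the orbit which lie in the ball occupy strips $-\nu,\ldots,\nu$.

Write $v=c+w(\epsilon)$. The points of the orbit alternately index monomials of $f_w$ and of $f_{\tau w}$, all in the progression $\xx^c(x_i/x_j)^r$. Let $\varphi$ and $\varphi'$ be the parts of $f_w$ and $f_{\tau w}$ on this progression. The ideal $I$ is homogeneous for the grading whose pieces are such progressions, so
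\[
\varphi'\in I^{k_{ij}},\qquad\varphi-\varphi'\in I^{k_{ij}+1}.
\]
Now $\varphi'$ involves at most $\nu$ consecutive monomials, and $\varphi-\varphi'$ involves at most $\nu+1$. By Lemma \ref{lem-div}, both are divisible by $\delta^{\max(0,k_{ij}+1-\nu)}$. So $\varphi$ is too, and hence so is $f(v)$.

If $i\leq m$ and $c_i(v)=0$, then $y_i$ divides $f(v)$ by definition. The factors of $e_v$ are powers of distinct primes of $R$, so $e_v$ divides $f(v)$.
\end{proof}

\subsection{Crossing walls}
We now invert the $x$'s. For $r\in\Z$, the operator $\tau_r=(x_i/x_j)^r\tau$ acts on $V$ as the reflection in the hyperplane $a_i-a_j=r$. Let $\cP(k)$ denote the localization of $\cP_{ij}(k)$ at the $x$'s and at $R\setminus\delta R$. Since $x_i/x_j\equiv1$ modulo $I$, Lemma \ref{lem-P} holds for these modules with any $\tau_r$ in place of $\tau$.

For integers $h,h'$ with $h+h'\geq-1$, define an $R$-module
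\[
N_{ij}(h,h')=\begin{cases}
\delta^{k+1}\cP(k)&\text{if }h+h'=2k+1,\\
\{f\in\delta^k\cP(k):f-\tau_{(h-h')/2}f\in\delta^{k+1}\cP(k)\}&\text{if }h+h'=2k.
\end{cases}
\]

\begin{lemma}\label{lem-chain}
Let $N=N_{ij}(h,h')$, and let $N'$ be obtained by increasing $h$ or $h'$ by one. Then $\delta N\subset N'\subset N$.
\end{lemma}
\begin{proof}
This is clear if $h+h'$ is even. Let $h+h'=2k-1$, so that $N=\delta^k\cP(k-1)$. Then $N'\subset\delta^k\cP(k)\subset N$. If $f=\delta^{k+1}g$ with $g\in\cP(k-1)$, then Lemma \ref{lem-P} gives $f\in\delta^k\cP(k)$ and
\[
f-\tau_rf=\delta^{k+1}\big(g-(-1)^{k-1}\tau_rg\big)\in\delta^{k+1}\cP(k).\qedhere
\]
\end{proof}

Consider points $\pi=(a,\kappa,\theta)\in\mathbb R^n\times\mathbb R_{\geq0}\times\mathbb R$. There are three kinds of walls:
\[
\text{(a) }a_i-a_j+\kappa\in\Z,\qquad\text{(b) }a_i+\theta\in\Z,\qquad\text{(c) }a_i-a_j\in\Z .
\]
Here $i\neq j$. Suppose that $\pi$ is on no wall of kind (a) or (b). Put $h_{ij}=\lfloor a_i-a_j+\kappa\rfloor$ and $h_i=\lfloor a_i+\theta\rfloor$. Note that $h_{ij}+h_{ji}\geq-1$.

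\begin{definition}
Let $\cM(\pi)$ be the $R$-module of all $f\in\Fun(W,R[\xx^{\pm1}])$ such that
\begin{enumerate}
\item $f\in N_{ij}(h_{ij},h_{ji})$ for all $i<j$;
\item $y_i^{\max(0,h_i-c_i(v))}$ divides $f(v)$ for all $i$ and all $v\in V$.
\end{enumerate}
\end{definition}

This definition is equivariant for the group $\Z^n\rtimes W$, acting on $a$ and on functions.

\begin{lemma}\label{lem-moves}
Let $\pi$ move across a single wall to $\pi'$.
\begin{enumerate}
\item If $h_{ij}$ or $h_i$ decreases, then $\cM(\pi)\subset\cM(\pi')$.
\item If $h_{ij}$ increases, then $\delta_{ij}\cM(\pi)\subset\cM(\pi')$. If $h_i$ increases, then $y_i\cM(\pi)\subset\cM(\pi')$.
\end{enumerate}
Moreover, if $\pi$ lies on the wall $a_i-a_j=r$, then $\partial=\delta_{ij}^{-1}(1-\tau_r)$ preserves $\cM(\pi)$.
\end{lemma}
\begin{proof}
Parts (1) and (2) follow from Lemma \ref{lem-chain} and the definition.

In the last case, $\tau_r$ fixes $\pi$, so it preserves $\cM(\pi)$. Also $h_{ij}-h_{ji}=2r$ and $h_{ij}+h_{ji}=2k$, where $k=\lfloor\kappa\rfloor$. For $f\in\cM(\pi)$, the element $\partial f$ lies in $\delta^k\cP(k)$ and is fixed by $\tau_r$. So it has no pole along $\delta$, and it lies in $N_{ij}(h_{ij},h_{ji})$. The other conditions hold for $f-\tau_rf$, and they are not affected by division by $\delta$.
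\end{proof}

\subsection{Elements with prescribed leading terms}
\begin{proof}[Proof of Theorem \ref{thm-leading}(2)]
Choose $\kappa$ very close to $k+1$, smaller than $k+1$ if $\ell=k$ and larger if $\ell=k+1$. Choose $\theta$ so that $\lfloor b_i+\theta\rfloor$ is $1$ for $i\leq m$ and is $0$ otherwise. We take $\kappa$ and $\theta$ algebraically independent over $\Q(\epsilon)$. At the point $\pi_1=(b,\kappa,\theta)$ we have, for $i<j$,
\[
(h_{ij},h_{ji})=(\ell,\ell)\text{ for inner pairs},\qquad(h_{ij},h_{ji})=(k+1,k)\text{ otherwise}.
\]
At the point $\pi_0=(v,0,\frac12)$ we have $h_{ij}+h_{ji}=-1$ and $h_i=c_i(v)$. So $[v]\in\cM(\pi_0)$.

Move along the segment from $\pi_0$ to $\pi_1$, with parameter $t\in[0,1]$. For $0<t<1$ the walls are met one at a time. Indeed, suppose that two walls with equations $\alpha,\beta$ are met together. Then $\alpha(\pi_0)\beta(\pi_1)=\beta(\pi_0)\alpha(\pi_1)\neq0$, and algebraic independence forces $\alpha$ and $\beta$ to be proportional.

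Start with $[v]$. At each wall apply the operation given by Lemma \ref{lem-moves}: the identity, multiplication by $\delta_{ij}$ or $y_i$, or $\partial$. This produces an element $F\in\cM(\pi_1)$, homogeneous in $\xx$.

\emph{The support.} Let $a(t)=v+t(b-v)$, and let $\Pi$ be the convex hull of $W(v-b)$. At time $t$ the support lies in $a(t)+t\Pi$. This is because each reflection that we use fixes the current point $a(t)$ and has a permutation as its linear part. At $t=1$ all coordinates of points of the support exceed $-\frac38$, so $F$ is supported on $V^+$.

The point $v$ is at distance $t|v-b|$ from $a(t)$. A reflected copy of $v$ is at the same distance at the moment of reflection, and is strictly nearer afterwards, since the segment is transverse to the wall. A point which is strictly nearer stays so. Hence all points of the support of $F$ other than $v$ lie in the open ball. For the same reason, each operator $\partial$ simply divides the coefficient of $[v]$ by $\delta_{ij}$.

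\emph{Symmetrization.} The point $\pi_1$ lies on the walls $a_i=a_j$ of the inner pairs. The operator
\[
\partial_\mu=\sum_{\sigma\in W_\mu}\sigma\circ\prod_{\text{inner}}\delta_{ij}^{-1}
\]
is a composite of the corresponding divided differences, so it preserves $\cM(\pi_1)$. Put
\[
f=\Theta^{-1}\partial_\mu(gF),\qquad\Theta=\prod_{\text{inner}}\delta_{ij}^{\ell}\prod_{\text{other}}\delta_{ij}^{k+1}.
\]
The group $W_\mu$ acts on $\Theta$, and hence on $f$, by $\sgn^\ell$. The conditions defining $\cM(\pi_1)$ show that $f$ has polynomial coefficients and lies in each localized module $\cP(k_{ij})$. No element that we inverted lies in the prime ideal $I_{ij}$, and the powers of $I_{ij}$ are primary. So $f\in\cG_k$. The conditions also give $f_w\in(x_i,y_i)$ for $i\leq m$. Thus $f\in M$, and $f$ has the required support.

\emph{The coefficient of $[v]$.} The factor $y_i$ occurs exactly when $h_i$ increases along the segment. This happens once if $i\leq m$ and $c_i(v)=0$, and never otherwise.

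Fix $i<j$, and put $q=\lfloor v_i-v_j\rfloor$ and $\nu=\nu_{ij}(v)$. At $\pi_0$ we have $(h_{ij},h_{ji})=(q,-q-1)$. We multiplied by $\pm\delta_{ij}$ once for each increase of $h_{ij}$ or $h_{ji}$. We divided by it $\nu$ times, counting the final operator $\partial_\mu$.

If the pair is not inner, then $\nu=|q|$, and the exponent of $\delta_{ij}$ is
\[
\max(0,k+1-q)+\max(0,k+1+q)-|q|=(k+1)+\max(0,k+1-\nu).
\]
If the pair is inner, we may assume by symmetry that $q\geq0$. Then $\nu=q+1$, and the exponent is
\[
\max(0,\ell-q)+(\ell+q+1)-(q+1)=\ell+\max(0,\ell+1-\nu).
\]
After dividing by $\Theta$ we obtain $f(v)=\pm ge_v$, and we may change the sign of $f$.
\end{proof}

\end{document}
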